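\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm,hyperref}

\newtheorem{Thm}{Theorem}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Fact}[Thm]{Fact}

\newcommand\F{\mathbb{F}_2}
\newcommand\R{\mathbb{R}}
\newcommand\E{\mathbf{E}}
\newcommand\pr{\mathbf{Pr}}
\newcommand\dcc{\mathsf{D^{CC}}}
\newcommand\pdt{\mathsf{D}_\oplus}
\newcommand\cmin{\mathsf{C}_{\oplus,\min}}
\newcommand\KL{\mathrm{KL}}
\newcommand\BC{\mathrm{BC}}
\newcommand\fold{\mathrm{fold}}

\begin{document}
\title{\bf A subpolynomial bound toward the Log-rank Conjecture\\ for XOR functions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the parity decision tree complexity $\pdt(f)$ of a Boolean function $f$ with at most $s$ nonzero Fourier coefficients, and the deterministic communication complexity of the XOR function $f(x\oplus y)$. We show that
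\begin{enumerate}
\item $\pdt(f)\le 2^{O((\log s)^{2/3})}$.
\item Every XOR function whose matrix has rank $r$ has a deterministic protocol of cost $2^{O((\log r)^{2/3})}=r^{o(1)}$.
\end{enumerate}
The best previous bounds were $O(\sqrt s)$ and $O(\sqrt r)$, and go back to Tsang, Wong, Xie and Zhang (2013). The Log-rank Conjecture, which predicts polylogarithmic bounds, remains open.

The proof rests on a structural result: if a sparse real function on $\F^n$ has a convolution square of small $\ell_1$-norm, then a noticeable part of its mass collides modulo a subspace of small dimension. We obtain it by conditioning on the sum of many samples from the spectrum, which turns a spectrum without such collisions into a low-degree real polynomial whose square nearly vanishes.
\end{abstract}

\section{Introduction}

\paragraph{Sparse Fourier spectra.}
A parity decision tree (PDT) computes a Boolean function $f$ by adaptively querying linear functions of the input. A tree of depth $t$ gives $f$ at most $4^t$ nonzero Fourier coefficients. Whether shallow trees account for all Boolean functions with a small Fourier sparsity $\|\hat f\|_0$ is a basic open question.

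\paragraph{The Log-rank Conjecture.}
The deterministic communication complexity $\dcc(F)$ of a Boolean matrix $F$ of real rank $r$ is at least $\log r$ \cite{MS82}. Lov\'asz and Saks \cite{LS88} conjectured that it is at most $\log^{O(1)}r$. Lovett \cite{Lov16} proved the bound $O(\sqrt r\log r)$, and Sudakov and Tomon \cite{ST23} improved it to $O(\sqrt r)$.

\paragraph{XOR functions and the square-root barrier.}
The two questions meet at the XOR functions $(f\circ\oplus)(x,y)=f(x\oplus y)$ \cite{MO09,ZS10}. The matrix $M_{f\circ\oplus}$ has rank $\|\hat f\|_0$ \cite{BC99}, and simulating a tree gives $\dcc(f\circ\oplus)\le2\pdt(f)$. Conversely, $\pdt(f)$ is polynomially bounded in $\dcc(f\circ\oplus)$ \cite{HHL18}.

Write $s=\|\hat f\|_0$ and let $d$ be the $\F$-degree of $f$. Tsang, Wong, Xie and Zhang \cite{TWXZ13} proved the two bounds
\[
\pdt(f)=O\big(2^{d^2/2}\log^{d-2}\|\hat f\|_1\big)
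\qquad\text{and}\qquad
\pdt(f)=O\big(d\,\|\hat f\|_1\big)=O(\sqrt s\log s).
\]
Zhang \cite{Zha26} recently improved the first to $O(4^d\log\|\hat f\|_1)$. Since $d$ can be as large as $\log s$, this does not help for general $f$. The second bound sharpens to $O(\sqrt s)$ (see \cite{MS20}), and the exponent $1/2$ has not been lowered since \cite{HHLO24,Tar26,Zha26}.

\subsection{Our approach, ideas, and results}

\paragraph{Result 1: a subpolynomial bound.}
We replace the exponent $1/2$ by $o(1)$, with no assumption on $f$.

\begin{Thm}\label{thm:main}
If $f:\F^n\to\{+1,-1\}$ has $\|\hat f\|_0\le s$, where $s\ge2$, then $\pdt(f)\le2^{O((\log s)^{2/3})}$.
\end{Thm}

\begin{Cor}
If $M_{f\circ\oplus}$ has rank $r\ge2$, then $\dcc(f\circ\oplus)\le2^{O((\log r)^{2/3})}$.
\end{Cor}

\paragraph{Result 2: folding along a subspace.}
Querying a basis of a subspace $U$ merges the Fourier coefficients in each coset of $U$. For $u:\F^n\to\R$ we measure the mass that gets merged by
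\[
\fold_U(u)=\|u\|_1-\sum_{C\in\F^n/U}\ \max_{a\in C}|u(a)|.
\]
A Boolean function satisfies $\|\hat f*\hat f\|_1=1$, which is usually far below the trivial bound $\|\hat f\|_1^2$. This cancellation alone forces folding.

\begin{Thm}\label{thm:fold}
There is a constant $c$ such that the following holds for all $s\ge2$, with $\epsilon=2^{-c(\log s)^{2/3}}$. Suppose that $u:\F^n\to\R$ has at most $s$ nonzero values, $\|u\|_1=1$ and $\|u*u\|_1\le\epsilon$. Then some subspace $U$ has $\dim U\le1/\epsilon$ and $\fold_U(u)\ge\epsilon$.
\end{Thm}

Theorem~\ref{thm:main} follows by applying this repeatedly to lower the spectral norm, and then using the degree-reduction algorithm of \cite{TWXZ13}.

\paragraph{Result 3: squares of spread polynomials.}
The cancellation is ruled out by a statement about real polynomials. Let $\|P\|_1$ be the sum of the absolute values of the coefficients of $P$. The \emph{weight} of a variable is the same sum, taken over the monomials that contain it.

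\begin{Thm}\label{thm:spread}
There is a constant $c'$ such that the following holds for all $s\ge2$ and $w\ge1$, with $\eta=2^{-c'(\log s)^{2/3}}$. Let $P$ be a real multilinear polynomial with at most $s$ monomials, degree at most $w$ and $\|P\|_1=1$. If every variable has weight at most $\eta/w^3$, then $\|P^2\|_1\ge\eta$.
\end{Thm}

A spectrum is not a polynomial of this kind. It comes with no preferred variables, and it may satisfy many accidental linear relations. To remove them, we draw $N$ samples from the distribution $|u|$ and condition on their sum. For a well-chosen $N$, two samples stay almost independent, so the conditional distribution inherits the cancellation in $u*u$. It also concentrates on a subspace of dimension not much larger than $N$.

Now delete one sample $a$. The subspace attached to the remaining sum is independent of $a$, so if no small subspace folds $u$, then $a$ is identified by its coset. On the other hand, this subspace still holds almost all of the conditional mass. Hence the linear functions vanishing on such subspaces separate points, although each of them is rarely nonzero. These functions are the variables to which we apply Theorem~\ref{thm:spread}.

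The proof of Theorem~\ref{thm:spread} conditions on a sum once more. This groups the variables so that a typical monomial has degree $O((\log s)^{1/3})$. At degree $D$ we bound the cancellation in a square by about $2^{-O(D^2)}$, which explains the exponent $2/3$.

\subsection{Related work}

The spectral norm was used as a progress measure for PDTs in \cite{TWXZ13} and by Shpilka, Tal and Volk \cite{STV17}. Mande and Sanyal \cite{MS20} folded along random subspaces, and proposed an additive conjecture that would improve on $\sqrt s$. Hatami, Hosseini, Lovett and Ostuni \cite{HHLO24} refuted it. They also showed that there need not be a single very popular folding direction, and Tarannikov \cite{Tar26} strengthened this example. These obstructions do not apply to Theorem~\ref{thm:fold}, which folds along a whole subspace. In the other direction, $\pdt(f)$ can be $\Omega((\log s)^{1.63})$ \cite{OWZ+14}. Theorem~\ref{thm:main} is stronger than the bound of \cite{Zha26} once $d$ exceeds a constant multiple of $(\log s)^{2/3}$. We do not improve that bound for small $d$.

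Several of our tools have earlier sources. That $\|PQ\|_1/(\|P\|_1\|Q\|_1)$ is bounded below in terms of the degrees is a theorem of Enflo \cite{Enf87}, developed by Beauzamy, Bombieri, Enflo and Montgomery \cite{BBEM90}. The extension to polynomials concentrated at low degrees also comes from those papers. We need a specific dependence on the degree, so we prove the versions we use. The entropy of one step of a random walk given its endpoint is classical \cite{KV83}, and the telescoping in Lemma~\ref{lem:local} is that of correlation rounding \cite{RT12}. Lemma~\ref{lem:iso} is a form of the entropic edge-isoperimetric inequality. The theme of Lemma~\ref{lem:dim}, that many additive relations force a small dimension, appears in work on large spectra \cite{Blo16} and on linear locally correctable codes \cite{KM23,AG24}.

\section{Preliminaries and notation}

We write $\log$ for the logarithm to base 2. Entropy and divergence use natural logarithms. All constants hidden in $O(\cdot)$ are absolute.

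\paragraph{Boolean functions.}
Boolean functions have range $\{+1,-1\}$; passing to $\{0,1\}$ changes the sparsity by at most one. We write $f=\sum_a\hat f(a)\chi_a$ with $\chi_a(x)=(-1)^{a\cdot x}$. If $f=(-1)^p$, then $\deg_2(f)$ is the degree of $p$ over $\F$. Let $\cmin(f)$ be the least co-dimension of an affine subspace on which $f$ is constant. We use the following known results.

\begin{Fact}\label{fact:known}
Let $f$ be a Boolean function.
\begin{enumerate}
\item $1\le\|\hat f\|_1\le\sqrt{\|\hat f\|_0}$. Restriction to an affine subspace increases neither $\|\hat f\|_1$ nor $\|\hat f\|_0$.
\item \cite{BC99} $\deg_2(f)\le\max\{1,\log\|\hat f\|_0\}$.
\item \cite{TWXZ13} $\cmin(f)=O(\|\hat f\|_1)$.
\item \cite{TWXZ13} If $f$ is non-constant but is constant on one coset of a subspace $V$, then on every coset of $V$ its $\F$-degree is less than $\deg_2(f)$.
\end{enumerate}
\end{Fact}

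\paragraph{Convolutions and polynomials.}
For finitely supported real functions on an abelian group, let $(u*v)(t)=\sum_{a+b=t}u(a)v(b)$, and let $\|u\|_0$ be the size of the support. We identify a polynomial with its coefficient function on $\mathbb Z^m$, so that multiplication is convolution. Subsets of $[m]$ are identified with $0/1$ vectors in $\mathbb Z^m$, and $z^B=\prod_{i\in B}z_i$. Since $\|u*v\|_1\le\|u\|_1\|v\|_1$, we have
\begin{equation}\label{eq:perturb}
\|v*v\|_1\le\|u*u\|_1+2\|u-v\|_1\qquad\text{whenever }\|u\|_1,\|v\|_1\le1 .
\end{equation}

\begin{Fact}\label{fact:transfer}
Let $P=\sum_a v(a)M_a$, where the $M_a$ are monomials. Let $\mathcal S$ be a set of pairs $(a,b)$ on which $M_aM_b$ is determined by $a+b$, and let $\tau=\sum_{(a,b)\notin\mathcal S}|v(a)v(b)|$. Then $\|P^2\|_1\le\|v*v\|_1+2\tau$.
\end{Fact}
\begin{proof}
The contribution of $\mathcal S$ to $v*v$ has norm at most $\|v*v\|_1+\tau$. Its contribution to $P^2$ is obtained by replacing each sum $a+b$ with the corresponding monomial, which cannot increase the norm. The other pairs add at most $\tau$.
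\end{proof}

\paragraph{Divergences.}
For distributions $\alpha,\beta$ let $\KL(\alpha\|\beta)=\sum_y\alpha(y)\ln(\alpha(y)/\beta(y))$ and $\BC(\alpha,\beta)=\sum_y\sqrt{\alpha(y)\beta(y)}$. We use the chain rule, data processing, and Pinsker's inequality $\|\alpha-\beta\|_1\le\sqrt{2\KL(\alpha\|\beta)}$. For every distribution $\gamma$ and event $A$, we also have
\begin{align}
-2\ln\BC(\alpha,\beta)&\le\KL(\gamma\|\alpha)+\KL(\gamma\|\beta),\label{eq:bc}\\
\big(\sqrt{\alpha(A)}-\sqrt{\beta(A)}\big)^2&\le\KL(\alpha\|\beta),\label{eq:event}\\
\textstyle\sum_y\min\{\alpha(y),\beta(y)\}&\ge\BC(\alpha,\beta)^2/2.\label{eq:min}
\end{align}
Eq.~\eqref{eq:bc} is Jensen's inequality for $\E_{y\sim\gamma}[\sqrt{\alpha(y)\beta(y)}/\gamma(y)]$. The left side of Eq.~\eqref{eq:event} is at most $\sum_y(\sqrt{\alpha(y)}-\sqrt{\beta(y)})^2=2-2\BC(\alpha,\beta)\le-2\ln\BC(\alpha,\beta)$, so Eq.~\eqref{eq:bc} with $\gamma=\alpha$ applies. Eq.~\eqref{eq:min} is Cauchy--Schwarz, using $\alpha\beta=\min\{\alpha,\beta\}\max\{\alpha,\beta\}$.

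\section{From folding to the PDT algorithm}

We first derive Theorem~\ref{thm:main} from Theorem~\ref{thm:fold}. Let $\epsilon$ be as in the latter.

\begin{Lem}\label{lem:cmin}
Every Boolean function $f$ with $\|\hat f\|_0\le s$ has $\cmin(f)=O(\epsilon^{-2}\log s)$.
\end{Lem}
\begin{proof}
Suppose that $\|\hat f\|_1^2\ge1/\epsilon$, and let $u=\hat f/\|\hat f\|_1$. As $f^2=1$, we have $\|u*u\|_1=\|\hat f\|_1^{-2}\le\epsilon$. Take $U$ from Theorem~\ref{thm:fold}, and restrict $f$ to $H=x+U^\perp$ for a uniformly random $x$. Up to signs, the Fourier coefficients of $f|_H$ are the sums $\sum_{a\in C}\hat f(a)\chi_a(x)$, one for each coset $C$ of $U$. By orthogonality and the AM--GM inequality,
\[
\E_x\Big|\sum_{a\in C}\hat f(a)\chi_a(x)\Big|
\le\Big(\sum_{a\in C}\hat f(a)^2\Big)^{1/2}
\le\frac12\Big(\max_{a\in C}|\hat f(a)|+\sum_{a\in C}|\hat f(a)|\Big).
\]
Summing over $C$, we find an $H$ of co-dimension at most $1/\epsilon$ with $\|\widehat{f|_H}\|_1\le(1-\epsilon/2)\|\hat f\|_1$.

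The sparsity stays at most $s$, so we can repeat this step. The spectral norm starts at no more than $\sqrt s$, and it falls below $\epsilon^{-1/2}$ within $O(\epsilon^{-1}\log s)$ steps. By Fact~\ref{fact:known}(3), another $O(\epsilon^{-1/2})$ linear restrictions make the function constant.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Run the following form of the algorithm of \cite{TWXZ13}. While the current function is non-constant, choose an affine subspace $x_0+V$ of least co-dimension on which it is constant, query a basis of $V^\perp$, and restrict to the coset of $V$ that contains the input. By Fact~\ref{fact:known}(4) and (2), there are at most $\log s$ rounds. By Lemma~\ref{lem:cmin}, each round makes $O(\epsilon^{-2}\log s)$ queries. The total is $2^{O((\log s)^{2/3})}$.
\end{proof}

\section{Conditioning on a random sum}\label{sec:sum}

Let $u$ be a function on an abelian group with $\|u\|_1=1$ and $\|u\|_0\le s$. Let $a_1,a_2,\ldots$ be independent samples from $\mu=|u|$, and put $S_N=a_1+\cdots+a_N$. For $N\ge2$ and $T$ in the support of $S_N$, let $\nu_T$ be the law of $a_1$ and $\pi_T$ the law of $(a_1,a_2)$, both conditioned on $S_N=T$. By symmetry, every $a_i$ with $i\le N$ has conditional law $\nu_T$. Define
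\[
u_T(a)=\mathrm{sign}(u(a))\,\nu_T(a),\qquad
\kappa_N(T)=\KL(\pi_T\,\|\,\nu_T\times\nu_T),\qquad
\kappa_N=\E\,\kappa_N(S_N).
\]
Thus $\kappa_N$ is the conditional mutual information $I(a_1;a_2\mid S_N)$.

\subsection{Cancellation survives}

\begin{Lem}\label{lem:local}
The following hold.
\begin{enumerate}
\item $\sum_{N\ge2}\kappa_N\le\ln s$.
\item For $T=S_N$, we have $\E\|u_T*u_T\|_1\le\|u*u\|_1+\sqrt{2\kappa_N}$.
\end{enumerate}
\end{Lem}
\begin{proof}
Let $g(N)=H(a_1\mid S_N)\in[0,\ln s]$. Since $a_2$ is independent of $(a_1,S_N-a_2)$, we have $H(a_1\mid a_2,S_N)=g(N-1)$. Hence $\kappa_N=g(N)-g(N-1)$, and the first item follows.

For the second item, define
\[
h_T(t)=\sum_{a+b=t}\mathrm{sign}(u(a)u(b))\,\pi_T(a,b)=(u*u)(t)\,\frac{\pr[S_{N-2}=T-t]}{\pr[S_N=T]},
\]
where $S_0=0$. The last expression gives $\E\|h_T\|_1\le\|u*u\|_1$. Replacing $\pi_T$ by $\nu_T\times\nu_T$ in the middle expression gives $u_T*u_T$. So $\|u_T*u_T-h_T\|_1\le\sqrt{2\kappa_N(T)}$ by Pinsker's inequality, and we finish by concavity of the square root.
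\end{proof}

\subsection{The summands lie in a small subspace}

In this subsection the group is $\F^n$. For a distribution $X$, we write $X+b$ for its translate by $b$.

\begin{Lem}\label{lem:iso}
Let $X,X'$ be distributions on $\F^n$, each supported on at most $\sigma$ points, and let $\beta>0$. The vectors $b$ with $\BC(X,X'+b)\ge\beta$ span a space of dimension at most $4\beta^{-2}\log(2\sigma)$.
\end{Lem}
\begin{proof}
Take $r$ linearly independent such vectors. After a change of basis they are $e_1,\ldots,e_r$. Let $Y$ be a random vector with law $p=\frac12X+\frac12X'$. By Eq.~\eqref{eq:min}, for each $i\le r$,
\[
\sum_y\min\{p(y),p(y+e_i)\}\ge\frac12\sum_y\min\{X(y),X'(y+e_i)\}\ge\beta^2/4 .
\]
A bit with probabilities $q$ and $1-q$ has entropy at least $2\ln2\cdot\min\{q,1-q\}$. So the entropy of $Y_i$ given all other coordinates is at least $(\ln2)\beta^2/4$. By the chain rule, $\ln(2\sigma)\ge H(Y)\ge r(\ln2)\beta^2/4$.
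\end{proof}

\begin{Lem}\label{lem:dim}
Let $N\ge2$ and $0<\delta\le1/2$. One can assign a subspace $W(T)$ to each $T$ in the support of $S_N$ so that
\[
\dim W(T)\le\frac N\delta\,2^{O(\sqrt{\ln(2s/\delta)})}
\qquad\text{and}\qquad
\pr[a_1\notin W(S_N)]\le\delta .
\]
\end{Lem}
\begin{proof}
Put $\ell=\lceil\sqrt{\ln(2s/\delta)}\,\rceil$ and $m_j=2^jN\lceil4/\delta\rceil$ for $0\le j\le\ell$.

\emph{The construction.} Let $m\ge2$ and let $Z$ be in the support of $S_{2m}$. Let $X_Z$ be the law of $S_m$ and $X'_Z$ the law of $a_2+\cdots+a_m$, both conditioned on $S_{2m}=Z$. Define
\[
V_m(Z)=\mathrm{span}\{b:\BC(X_Z,X'_Z+b)\ge e^{-2\ell}\}.
\]
Lemma~\ref{lem:iso} gives $\dim V_m(Z)\le D_m:=4e^{4\ell}\log(2s^m)$. Let $W_m(T)$ be the span of all $b$ with
\begin{equation}\label{eq:W}
\pr\big[b\in V_m(T+a_{N+1}+\cdots+a_{2m})\big]\ge1/4 ,
\end{equation}
and let $W(T)=\sum_{j<\ell}W_{m_j}(T)$.

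If $r$ independent vectors satisfy Eq.~\eqref{eq:W}, then the random subspace there contains at least $r/4$ of them in expectation, and never more than $D_m$. So $\dim W_m(T)\le4D_m$. Since $\log(2s^m)\le2m\ell^2$, summing over $j$ gives $\dim W(T)\le2^{O(\ell)}N/\delta$.

The values $b$ with $\mu(b)<\delta/(2s)$ have total probability at most $\delta/2$. Fix any $b$ with $\mu(b)\ge\delta/(2s)$. It remains to show that $\pr[b\notin W(S_N)\mid a_1=b]\le\delta/2$.

\emph{A good scale for $b$.} Let $\psi(m)$ be the divergence of the law of $S_m$ given $a_1=b$ from the law of $S_m$. It is non-increasing in $m$ by data processing, and $0\le\psi(m)\le\ln(1/\mu(b))\le\ell^2$. Hence some $m=m_j$ with $j<\ell$ satisfies
\[
\psi(m)-\psi(2m)\le\ell .
\]
Let $Q_Z$ be the law of $S_m$ given $S_{2m}=Z$ and $a_1=b$. Then $Q_Z+b$ is the law of $a_2+\cdots+a_m$ under the same conditioning. In the next two displays, $Z$ has the law of $S_{2m}$ given $a_1=b$.

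Conditioning on $a_1=b$ changes the law of $(S_m,S_{2m})$ by divergence $\psi(m)$, because $S_{2m}-S_m$ is independent of $(a_1,S_m)$. The chain rule gives
\[
\E\,\KL(Q_Z\|X_Z)=\psi(m)-\psi(2m)\le\ell .
\]
The pair $(a_2+\cdots+a_m,\,S_{2m})$ is in bijection with $(a_2+\cdots+a_m,\ a_1+a_{m+1}+\cdots+a_{2m})$. Conditioning on $a_1=b$ therefore changes its law by divergence $\psi(m+1)$, and
\[
\E\,\KL(Q_Z+b\,\|\,X'_Z)=\psi(m+1)-\psi(2m)\le\ell .
\]
By Eq.~\eqref{eq:bc} with $\gamma=Q_Z$, the nonnegative quantity $-\ln\BC(X_Z,X'_Z+b)$ has expectation at most $\ell$. Markov's inequality shows that
\[
\xi=\mathbf 1\big[b\in V_m(b+a_2+\cdots+a_{2m})\big]\qquad\text{has}\qquad\E\xi\ge1/2 .
\]

\emph{Returning to $N$ samples.} The variable $\xi$ is a symmetric function of $a_2,\ldots,a_{2m}$. Among these samples we can choose $2m/N$ disjoint groups of size $N-1$. The conditional expectations of $\xi-\E\xi$ given the separate groups are orthogonal projections of $\xi-\E\xi$ onto mutually orthogonal spaces. They have equal variances, whose sum is at most $\mathrm{Var}(\xi)\le1/4$. Thus $\xi_0=\E[\xi\mid a_2,\ldots,a_N]$ has variance at most $N/(8m)$, and Chebyshev's inequality gives
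\[
\pr[\xi_0<1/4]\le2N/m\le\delta/2 .
\]
Finally, $\xi_0$ is the probability in Eq.~\eqref{eq:W} for $T=b+a_2+\cdots+a_N$. So $\xi_0\ge1/4$ implies $b\in W(T)$.
\end{proof}

\section{Squares of real polynomials}

This section proves Theorem~\ref{thm:spread}. We treat polynomials of low degree first.

\subsection{Low degree}

\begin{Lem}\label{lem:finite}
Let $D\ge1$ and $K=2D^24^D$. Let $Q=\sum_I\phi(I)y^I$, where $I$ ranges over the $D$-subsets of $[K]$, the $\phi(I)$ are real, and $|\phi(I)|\ge\tau>0$ for all $I$. Then some multilinear monomial has a coefficient of absolute value at least $\tau^2K^{-D}/2$ in $Q^2$.
\end{Lem}
\begin{proof}
We first rescale the variables. Consider $\sum_I\phi(I)^2\exp(2\sum_{l\in I}t_l)$ on the hyperplane $\sum_lt_l=0$. For $t\ne0$ on this hyperplane, the $D$ largest coordinates have a positive sum. So the function tends to infinity with $|t|$ and attains its minimum at some $t$. Let
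\[
\tilde Q(y)=\lambda\,Q(e^{t_1}y_1,\ldots,e^{t_K}y_K)=\sum_I\tilde\phi(I)y^I,
\]
where $\lambda>0$ makes $\sum_I\tilde\phi(I)^2=1$. At the minimum, $\sum_{I\ni l}\tilde\phi(I)^2$ is the same for all $l$, and hence equals $D/K$.

Write $\|\cdot\|_2$ for the $\ell_2$-norm of the coefficients. For $y$ uniform on the complex torus,
\[
\|\tilde Q^2\|_2^2=\E|\tilde Q(y)|^4\ge\big(\E|\tilde Q(y)|^2\big)^2=1 .
\]
The part of $\tilde Q^2$ divisible by $y_l^2$ is $y_l^2(\partial_l\tilde Q)^2$. A monomial of $(\partial_l\tilde Q)^2$ has at most $4^D$ ordered factorizations into multilinear monomials. By Cauchy--Schwarz, $\|(\partial_l\tilde Q)^2\|_2^2\le4^D(D/K)^2$. The non-multilinear monomials thus contribute at most $4^DD^2/K=1/2$ to $\|\tilde Q^2\|_2^2$.

It follows that some $y^J$ with $|J|=2D$ has a coefficient of absolute value at least $K^{-D}/2$ in $\tilde Q^2$. Take any $D$-subset $I$ of $J$. The ratio of this coefficient to $\tilde\phi(I)\tilde\phi(J\setminus I)$ is at least $K^{-D}/2$ in absolute value, because $|\tilde\phi|\le1$. This ratio is unchanged when we undo the rescaling, which proves the lemma.
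\end{proof}

The next lemma is a quantitative form of Enflo's inequality for squares. We allow a mild dependence on the number of variables.

\begin{Lem}\label{lem:enflo}
If $P$ is a real polynomial of degree at most $D$ in at most $m$ variables, where $D\ge1$ and $m\ge2$, then
$\|P^2\|_1\ge2^{-O(D^2)}(\log m)^{-2D}\,\|P\|_1^2$.
\end{Lem}
\begin{proof}
Homogenizing with one new variable changes neither norm. So assume that $P$ is homogeneous of degree $D$ in $m+1$ variables, with $\|P\|_1=1$. Let $K=2D^24^D$, and let $\zeta^{1},\ldots,\zeta^{K}\in\R^{m+1}$ have independent standard Cauchy entries. Let $Q=\sum_I\phi(I)y^I$ be the multilinear part of $P(\sum_ly_l\zeta^l)$. For $|J|=2D$, the coefficient $\Phi(J)$ of $y^J$ in $Q^2$ is also its coefficient in $P^2(\sum_ly_l\zeta^l)$.

For $I=\{l_1,\ldots,l_D\}$ we have
\[
\phi(I)=\sum_{i_1,\ldots,i_D}(\partial_{i_1}\cdots\partial_{i_D}P)\;\zeta^{l_1}_{i_1}\cdots\zeta^{l_D}_{i_D}.
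\]
This is a $D$-linear form whose coefficients have $\ell_1$-norm $D!$. In the same way, $\Phi(J)$ is a $2D$-linear form with norm $(2D)!\,\|P^2\|_1$.

\emph{All $\phi(I)$ are large.} We claim that a nonzero $j$-linear form $F$ in $j$ independent Cauchy vectors satisfies
\begin{equation}\label{eq:neg}
\E|F|^{-1/2}\le2^{j/2}\|F\|_1^{-1/2}.
\end{equation}
This is trivial for $j=0$. Otherwise write $F=\sum_i\zeta_iF_i$, where $\zeta$ is the last vector, omit the zero forms, and put $p_i=\|F_i\|_1/\|F\|_1$. Given the other vectors, $F$ is distributed as $\sum_i|F_i|$ times a standard Cauchy variable $C$, and $\E|C|^{-1/2}=\sqrt2$. By convexity,
\[
\Big(\sum_i|F_i|\Big)^{-1/2}\le\sum_ip_i\big(|F_i|/p_i\big)^{-1/2}.
\]
Each form $F_i/p_i$ has norm $\|F\|_1$, so Eq.~\eqref{eq:neg} follows by induction.

Put $\tau=2^{-D}K^{-2D}/16$. Markov's inequality gives $\pr[|\phi(I)|<\tau]\le K^{-D}/4$. So with probability at least $3/4$, all $|\phi(I)|$ are at least $\tau$.

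\emph{All $\Phi(J)$ are small.} Put $\Lambda=4(m+1)K$. Since $\pr[|C|>\Lambda]\le1/\Lambda$, the event $A$ that all entries lie in $[-\Lambda,\Lambda]$ has probability at least $3/4$. Also $\E[|C|\mathbf 1_{|C|\le\Lambda}]=\frac1\pi\ln(1+\Lambda^2)\le\ln\Lambda$. The factors in each term of $\Phi(J)$ are independent, so
\[
\E\Big[\mathbf 1_A\sum_J|\Phi(J)|\Big]\le\binom K{2D}(2D)!\,\|P^2\|_1(\ln\Lambda)^{2D}\le(K\ln\Lambda)^{2D}\|P^2\|_1 .
\]
With probability at least $1/2$, therefore, every $|\Phi(J)|$ is at most four times the right side.

Some outcome has both properties. For it, Lemma~\ref{lem:finite} gives
\[
\tau^2K^{-D}/2\le4(K\ln\Lambda)^{2D}\|P^2\|_1 .
\]
The result follows, since $K=2^{O(D)}$ and $\ln\Lambda=O(D\log m)$.
\end{proof}

From now on we assume that
\[
s=2^{k^3}\quad\text{for an integer }k\ge2 .
\]
This loses nothing in Theorems~\ref{thm:fold} and~\ref{thm:spread}. In both, $s$ is only an upper bound on a support size, and decreasing $\epsilon$ or $\eta$ weakens the statement. Rounding $s$ up to this form multiplies $(\log s)^{2/3}$ by at most $4$.

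\begin{Cor}\label{cor:conc}
There is a number $\rho=2^{-O(k^2)}\le1$ with the following property. Suppose that $\|P\|_1=1$, $\|P\|_0\le s$, and the monomials of degree at most $8k$ carry at least half of $\|P\|_1$. Then $\|P^2\|_1\ge\rho$.
\end{Cor}
\begin{proof}
A polynomial of degree at most $32k$ with at most $s$ monomials involves at most $32ks$ variables. By Lemma~\ref{lem:enflo}, every such polynomial $Q$ satisfies $\|Q^2\|_1\ge\gamma\|Q\|_1^2$ for some fixed $\gamma=2^{-O(k^2)}\le1$.

Define $r\in(0,1)$ by $r^{16k}=\gamma/24$. Let $P_r(z)=P(rz)$, and let $Q$ be the part of $P_r$ of degree at most $32k$. Then $\|Q\|_1\ge r^{8k}/2$ and $\|P_r-Q\|_1\le r^{32k}$. By Eq.~\eqref{eq:perturb},
\[
\|P^2\|_1\ge\|P_r^2\|_1\ge\gamma r^{16k}/4-2r^{32k}=\gamma^2/144 .\qedhere
\]
\end{proof}

\subsection{Spread polynomials}

\begin{proof}[Proof of Theorem~\ref{thm:spread}]
Let $u$ be the coefficient function of $P$ on $\mathbb Z^m$, and use the notation of Section~\ref{sec:sum}. The samples $a_i$ are now sets of size at most $w$. Take $\rho$ from Corollary~\ref{cor:conc} and put $N_0=\lceil512kw/\rho^2\rceil$.

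The sum of $1/N$ over $N_0\le N<2^{k^2}N_0$ is at least $k^2\ln2$, while $\sum_N\kappa_N\le k^3\ln2$ by Lemma~\ref{lem:local}. So some $N$ in this range has $\kappa_N\le k/N$. Note that $N\le w\,2^{O(k^2)}$, with a constant that does not depend on $c'$.

Two independent samples intersect with probability at most $w\cdot\eta/w^3$. If $c'$ is large enough, then $a_1,\ldots,a_N$ are pairwise disjoint except with probability $N^2\eta/w^2\le1/4$. By Lemma~\ref{lem:local} and two uses of Markov's inequality, we can fix a value $T\in\{0,1\}^m$ of $S_N$ with
\[
\kappa_N(T)\le4k/N,\qquad\|u_T*u_T\|_1\le4\|P^2\|_1+4\sqrt{2k/N}.
\]

\emph{Grouping the variables.} Given $S_N=T$, the samples partition the set $T$. This has two consequences. First, each element of $T$ lies in a sample from $\nu_T$ with probability exactly $1/N$. Second, $\pi_T$ is supported on disjoint pairs. By Eq.~\eqref{eq:event}, two \emph{independent} samples from $\nu_T$ then intersect with probability at most $4k/N$.

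For a value $(B_1,\ldots,B_N)$ of $(a_1,\ldots,a_N)$, let $p_i=\pr_{B\sim\nu_T}[B\cap B_i\ne\emptyset]$. The average of $\sum_ip_i$, conditioned on $S_N=T$, is at most $4k$. Fix a partition $B_1,\ldots,B_N$ of $T$ with
\[
\sum_ip_i\le4k .
\]
It also satisfies $p_i\le|B_i|/N\le w/N$ for all $i$.

Introduce a variable $y_E$ for each nonempty set $E$ contained in one of the $B_i$, and define
\[
M_B=\prod_{i:\,B\cap B_i\ne\emptyset}y_{B\cap B_i}\quad(B\subseteq T),\qquad\tilde P=\sum_Bu_T(B)M_B .
\]
Different sets $B$ give different monomials, so $\|\tilde P\|_1=1$ and $\|\tilde P\|_0\le s$. The expected degree of $M_B$ under $\nu_T$ is $\sum_ip_i\le4k$. Hence Corollary~\ref{cor:conc} applies, and $\|\tilde P^2\|_1\ge\rho$.

\emph{Comparing the squares.} If no $B_i$ meets both $B$ and $B'$, then $M_BM_{B'}=M_{B+B'}$. The remaining pairs have $\nu_T\times\nu_T$-measure at most $\sum_ip_i^2\le4kw/N$. By Fact~\ref{fact:transfer} and the choice of $N_0$,
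\[
\rho\le\|\tilde P^2\|_1\le4\|P^2\|_1+4\sqrt{2k/N}+8kw/N\le4\|P^2\|_1+\rho/2 .
\]
So $\|P^2\|_1\ge\rho/8$, which is at least $\eta$ for large enough $c'$.
\end{proof}

\section{Proof of the folding theorem}

\begin{proof}[Proof of Theorem~\ref{thm:fold}]
We use the notation of Section~\ref{sec:sum} for the given function $u$ on $\F^n$.

\emph{Parameters.} Take $\eta$ from Theorem~\ref{thm:spread} and put $\delta=\eta/100$. Let $\Gamma\ge1$ be such that the dimension bound of Lemma~\ref{lem:dim}, with error $\delta$, is at most $N\Gamma$ for every $N$. We can take $\Gamma=2^{O(k^2)}$. Put
\[
w=5k^3\Gamma/\delta^2,\qquad N_0=\lceil5k^3w^3/\delta^2\rceil .
\]
By Lemma~\ref{lem:local}, some $N$ with $N_0<N\le2N_0$ has $\kappa_N\le k^3/N_0\le2k^3/N$. Put $\theta=5k^3/(\delta N)$. Then
\begin{equation}\label{eq:param}
\sqrt{2\kappa_N}\le\delta,\qquad\theta\le\delta/w^3,\qquad N\Gamma\theta=\delta w .
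\end{equation}
Apply Lemma~\ref{lem:dim} twice. Let $W$ be the assignment for $N$ samples and error $\delta$. Let $W'$ be the assignment for $N-1$ samples and error $1/N$. Since $N=2^{O(k^2)}$, all the subspaces $W'(\cdot)$ have dimension at most some $R=2^{O(k^2)}$.

Suppose that $\|u*u\|_1\le\delta$, and that $\fold_U(u)<\delta$ for every subspace $U$ of dimension at most $R$. We derive a contradiction. This proves the theorem with $\epsilon=\min\{\delta,1/R\}$.

\emph{Good elements.} Order the support of $u$ by non-increasing $|u|$, breaking ties arbitrarily. Call an element $a$ a \emph{$U$-leader} if it is the first element of the support in $a+U$. Then $\fold_U(u)$ is the probability that a sample from $\mu$ is not a $U$-leader.

Call $a$ in the support of $\nu_T$ \emph{good for $T$} if
\begin{enumerate}
\item[(i)] $a\in W(T)$;
\item[(ii)] $a$ is a $W'(T+a)$-leader;
\item[(iii)] $q(T,a):=\pr_{b\sim\nu_T}[b\notin W'(T+a)]\le\theta$.
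\end{enumerate}
For $(T,a)=(S_N,a_1)$, each condition fails with probability at most $\delta$. For (i), this is Lemma~\ref{lem:dim}. For (ii), the subspace $W'(S_N+a_1)=W'(a_2+\cdots+a_N)$ is independent of $a_1$ and has dimension at most $R$, so our assumption applies.

For (iii), let $\alpha$ be the law of $(S_N,a_1,a_2)$. Let $\beta$ be the law of $(T,a,b)$, where $T=S_N$ and $a,b$ are independent samples from $\nu_T$. Then $\KL(\alpha\|\beta)=\kappa_N$. The event $A=\{b\notin W'(T+a)\}$ has $\alpha(A)\le1/N$ by the choice of $W'$. By Eq.~\eqref{eq:event},
\[
\E\,q(S_N,a_1)=\beta(A)\le2\alpha(A)+2\kappa_N\le5k^3/N=\delta\theta ,
\]
and Markov's inequality gives the claim.

Together with Lemma~\ref{lem:local} and Eq.~\eqref{eq:param}, this lets us fix $T$ with
\begin{equation}\label{eq:T}
\nu_T(\text{not good})+\|u_T*u_T\|_1\le5\delta .
\end{equation}

\emph{Coordinates.} For each good $a$, take all linear functions on $\F^n$ that vanish on $W'(T+a)$, and restrict them to $W(T)$. From all the functions so obtained, choose a maximal linearly independent subset $\ell_1,\ldots,\ell_m$. Then $m\le\dim W(T)\le N\Gamma$. For $b\in W(T)$, let
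\[
B(b)=\{i:\ell_i(b)=1\}\subseteq[m].
\]
This map has three properties.
\begin{enumerate}
\item[(a)] If $B(a)$ and $B(b)$ are disjoint, then $B(a+b)=B(a)\cup B(b)$. This holds by linearity.
\item[(b)] For every $i$, we have $\nu_T(\{b\in W(T):i\in B(b)\})\le\theta$. Indeed, $\ell_i$ comes from a function vanishing on $W'(T+a)$ for some good $a$, and (iii) applies.
\item[(c)] The map is injective on good elements. To see this, let $a,a'$ be good, with $a'$ before $a$ in the order. By (ii), $a+a'\notin W'(T+a)$. So some linear function vanishes on $W'(T+a)$ and equals $1$ at $a+a'$. Its restriction to $W(T)$ is a combination of the $\ell_i$, and hence $B(a)\ne B(a')$.
\end{enumerate}

\emph{The polynomial.} By (b) and Markov's inequality, the elements $b\in W(T)$ with $|B(b)|>w$ have $\nu_T$-measure at most $m\theta/w\le\delta$. Let $v$ agree with $u_T$ on the good elements $a$ with $|B(a)|\le w$, and vanish elsewhere. By Eqs.~\eqref{eq:T} and \eqref{eq:perturb},
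\[
\|v\|_1\ge1-6\delta\ge1/2,\qquad\|v*v\|_1\le12\delta .
\]
Define the multilinear polynomial
\[
P=\sum_av(a)\,z^{B(a)} .
\]
It has at most $s$ monomials and degree at most $w$. By (c), $\|P\|_1=\|v\|_1$. By (b), each variable has weight at most $\theta$. The pairs $(a,b)$ with $B(a)\cap B(b)\ne\emptyset$ therefore have total weight $\sum|v(a)v(b)|\le w\theta\le\delta$. By (a) and Fact~\ref{fact:transfer}, $\|P^2\|_1\le14\delta$.

In the normalized polynomial $P/\|P\|_1$, every variable has weight at most $2\theta\le\eta/w^3$. Its square has norm at most $56\delta<\eta$. This contradicts Theorem~\ref{thm:spread}.
\end{proof}

\section{Concluding remarks}

The main open problem is still whether $\pdt(f)\le\log^{O(1)}\|\hat f\|_0$. Our exponent $2/3$ comes from the factor $2^{-O(D^2)}$ in Lemma~\ref{lem:enflo}. Can this factor be improved to $2^{-O(D\log D)}$?

Theorem~\ref{thm:fold} alone cannot settle the conjecture, since its exponent $2/3$ cannot be lowered below $1/2$. To see this, let $p=2^t$ with $t\ge1$, and let $H$ be a $p\times p$ Hadamard matrix. Define $u_0$ on $\F^{2p}$ by $u_0(e_i+e_{p+j})=H_{ij}/p^2$, and by zero elsewhere. At least a quarter of the quadruples $(i,j,i',j')$ satisfy $H_{ij}H_{i'j'}=-H_{ij'}H_{i'j}$. They cancel in pairs in $u_0*u_0$, so $\|u_0*u_0\|_1\le3/4$. The $t$-th tensor power $u$ then has $\log\|u\|_0=2t^2$ and $\|u*u\|_1\le(3/4)^t$. For any subspace $U$, choose $\dim U$ coordinates onto which $U$ projects injectively. Vectors that vanish on these coordinates lie in distinct cosets of $U$, and each coordinate is nonzero on mass $1/p$. Hence $\fold_U(u)\le2^{-t}\dim U$, and the conclusion of the theorem fails for $\epsilon=(3/4)^t$. A polylogarithmic bound must therefore use more about Boolean functions than the approximate cancellation used here.

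Finally, conditioning on a sum relies on the group structure. It would be interesting to find a substitute for general matrices of rank $r$, where $O(\sqrt r)$ is still the best bound.

\end{document}
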